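\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathcal R}

\begin{document}

\title[Nielsen equivalence in knot groups]{Undecidability of Nielsen equivalence in hyperbolic knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a hyperbolic knot in $S^3$ and a number $n$ such that the generating $n$-tuples of the knot group have the following properties:
\begin{enumerate}
\item No algorithm decides whether two of them are Nielsen equivalent.
\item No algorithm decides whether one of them comes from a Heegaard splitting.
\item There are two inequivalent ones that become equivalent in every finite quotient.
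\end{enumerate}
\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the question whether the generating tuples of the fundamental group of a hyperbolic 3-manifold can be classified up to Nielsen equivalence.

\smallskip For a closed manifold there are only finitely many Nielsen classes of each size, by a theorem of Kapovich and Weidmann \cite{KW1}. Heusener and Weidmann \cite{HW} discovered that a cusp changes the picture. If a hyperbolic 2-bridge knot group is generated by the meridians $m$ and $gmg^{-1}$, and $l$ is the longitude, then the pairs $(m,gl^N)$ represent infinitely many classes. For large $N$ these classes are distinguished by the exponent. One might therefore hope to describe the Nielsen classes of any cusped manifold by finitely many families with peripheral parameters, and to tell from the parameters which tuples are equivalent. The finiteness theorems of Weidmann and Weller \cite{WW} support the first half of this hope. We show that the second half fails as badly as possible.

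\begin{thm}\label{thma}
There exist a hyperbolic knot in $S^3$ with exterior $M$ and a generating $n$-tuple $\T^\circ$ of $\pi_1(M)$ such that no algorithm decides whether a given generating $n$-tuple of $\pi_1(M)$ is Nielsen equivalent to $\T^\circ$.
\end{thm}

The knot and the number $n$ are fixed, and the input consists of $n$ words in a fixed generating set. The main topological interest of Nielsen classes lies in their relation to Heegaard splittings, see \cite{LM}. Tuples that come from a splitting are called geometric, and almost all of the pairs in \cite{HW} are not. In our example the geometric tuples cannot be recognized.

\begin{thm}\label{thmb}
For the same $M$ and $n$, no algorithm decides whether a given generating $n$-tuple of $\pi_1(M)$ is geometric.
\end{thm}

Nielsen equivalence is known to be undecidable in some word-hyperbolic groups. For arbitrary tuples this follows from the unsolvability of the membership problem, and for generating tuples it is due to Kapovich and Weidmann \cite{KW2}. In 3-manifold groups, however, the word, conjugacy and membership problems are all solvable \cite{AFW,FW}. Moreover Lackenby \cite{La} gave an algorithm that finds all Heegaard splittings of bounded genus of a hyperbolic knot exterior. We know of no earlier 3-manifold group with undecidable Nielsen equivalence. Our number $n$ is large, we do not claim that it is the rank of $\pi_1(M)$, and the problem remains open for 2-bridge knots.

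\smallskip The tuples we use are those of \cite{HW} with several parameters:
\[\T(z)=(m,y_1,\ldots,y_r,x_1l^{z_1},\ldots,x_kl^{z_k}),\qquad z\in\Z^k.\]
The knot is built so that, when certain exponents coincide, a prescribed power of $l$ lies in the subgroup generated by all entries but one. The exponent of the remaining entry can then be changed by Nielsen moves. Such moves suffice to simulate a counter machine. The main work is to show that there are no other equivalences, and as in \cite{HW} this is done by controlling the images of all primitive elements. The idea of using Whitehead's lemma to keep primitive elements away from a given word or cusp is taken from Y.~Minsky's work on primitive stability \cite{Mi2}. Small cancellation theory was used to separate Nielsen classes in \cite{KW2}.

\smallskip We begin with a lemma on primitive elements and then describe the moves on $\Z^k$ that are to be realized. We realize them first in a small cancellation group. We then show that this group is the fundamental group of a 3-manifold which can be closed up to a knot exterior, and we conclude with the proof of the main theorem.

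\section{Nielsen equivalence and primitive elements}

An $n$-tuple $\T$ in a group $G$ is the same as a homomorphism $\phi_\T\colon F_n\to G$. Two tuples are \emph{Nielsen equivalent}, written $\T\sim\T'$, if $\phi_{\T'}=\phi_\T\circ\alpha$ for some automorphism $\alpha$ of $F_n$. In this case each entry of $\T'$ is the image under $\phi_\T$ of a \emph{primitive} element, i.e.\ of a member of a basis. Multiplying an entry by an element of the subgroup generated by the other entries does not change the Nielsen class.

Let $M$ be a knot exterior. A Heegaard splitting decomposes $M$ into a handlebody $U$ and a compression body. The images of the bases of $\pi_1(U)$ form a Nielsen class of generating tuples of $\pi_1(M)$ which depends only on the isotopy class of the splitting. The tuples arising in this way are called \emph{geometric}.

\smallskip Fix a basis of a free group of rank at least $2$. The \emph{Whitehead graph} of a cyclically reduced word has the basis elements and their inverses as vertices, and an edge from $a$ to $b^{-1}$ for each subword $ab$ of the cyclic word. A graph is \emph{2-connected} if it is connected and has no cut vertex. The following is due to Whitehead and Stallings, see \cite{St}.

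\begin{prop}\label{whitehead}
If a non-trivial cyclically reduced word lies in a proper free factor, then its Whitehead graph is not 2-connected.
\end{prop}

Let $F=A*\langle x\rangle$, where $A$ is free with a given basis $\mathcal A$ of at least two elements. A cyclically reduced word of $F$ \emph{fills $A$} if the subgraph of its Whitehead graph spanned by $\mathcal A^{\pm1}$ is 2-connected.

\begin{lem}\label{descent}
Let $p\in F$ be primitive. Then there are $u,v\in A$ and a cyclically reduced primitive word $q$ that does not fill $A$, such that $p$ is conjugate to the image of $q$ under the substitution $x\mapsto uxv$.
\end{lem}

\begin{proof}
These substitutions form a group of automorphisms of $F$. Let $q$ be a shortest cyclic word in the orbit of $p$, and suppose that $q$ fills $A$. Then $q$ involves $x$, as otherwise it would be primitive in $A$, contradicting Proposition~\ref{whitehead}. Since $q$ is not a power of $x$, each of the vertices $x$ and $x^{-1}$ has a neighbor in $\mathcal A^{\pm1}$. Thus the Whitehead graph is connected, and by Proposition~\ref{whitehead} it has a cut vertex $c$, which must lie in $\mathcal A^{\pm1}$.

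There are two possibilities. Either all edges at one of $x^{\pm1}$, say at $x$, end at $c$. Then $x\mapsto xc$ shortens $q$. Or all edges leaving $\{x,x^{-1}\}$ end at $c$. Then $x\mapsto c^{-1}xc$ shortens $q$. Both contradict the choice of $q$.
\end{proof}

\section{Register games}

Let $k\ge2$. We call $1,\ldots,k$ \emph{registers}, and elements of $\Z^k$ \emph{positions}. For $1\le a<k$ the \emph{gap} $a$ is adjacent to the registers $a$ and $a+1$, and its value at $z$ is
\[d_a(z)=z_{a+1}-z_a.\]
A \emph{lock} for the register $i$ is a pair $(i,Z)$, where $Z$ is a non-empty set of gaps not adjacent to $i$. It is \emph{open} at $z$ if $d_a(z)=0$ for all $a\in Z$.

A \emph{game} consists of a finite set of locks and, for each register $i$ that has a lock, a gap $o(i)$ not adjacent to $i$. If some lock for $i$ is open at $z$, then adding a multiple of $d_{o(i)}(z)$ to $z_i$ is called a \emph{move}. Neither the state of the lock nor $d_{o(i)}(z)$ depends on $z_i$. Hence moves are reversible, and two consecutive moves of the same register amount to one move. We write $z\approx z'$ if $z$ and $z'$ are connected by moves, and we put
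\[z^\circ=(0,1,\ldots,1).\]

\begin{prop}\label{game}
There exist a game and a computable sequence of positions $z^\nu$, $\nu\in\mathbb N$, with $d_1(z^\nu)=1$, such that $\{\nu\mid z^\nu\approx z^\circ\}$ is not recursive.
\end{prop}

\begin{proof}
\emph{Step 1.} By M.~Minsky \cite[Chapter 14]{Mi1} there is a program for two counters $a,b\in\mathbb N$ whose halting problem is undecidable. It has an initial state $s_0$ and a halting state $s_h$. Each instruction either increases a counter, or decreases a counter if it is positive and branches otherwise. If we encode $(a,b)$ by $2^a3^b$, then the program turns into finitely many rules
\[(s,\alpha q+\beta)\mapsto(s',\alpha'q+\beta')\qquad(q\in\Z)\]
with $\alpha,\alpha'>0$. For instance, a conditional decrease of $a$ gives the rules $(s,2q)\mapsto(s',q)$ and $(s,2q+1)\mapsto(s'',2q+1)$.

The left hand sides are disjoint and none of them has the state $s_h$. So the rules define a partial map, and the orbit of a pair reaches $s_h$ iff the orbit of its image does. As in Post's argument \cite{Po}, we may therefore use the rules in both directions without changing the set of those $\nu$ for which $s_h$ can be reached from $(s_0,\nu)$. This set is not recursive.

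\smallskip \emph{Step 2.} We replace the rules by a finite graph without loops whose vertices include the states. One walks along it in either direction, carrying two integers $n_1,n_2$. An \emph{addition edge} adds $1$ to one of the $n_c$ in one direction and subtracts $1$ in the other. A \emph{test edge} can only be crossed if a specified $n_c$ is zero.

For each rule we join $s$ to $s'$ by a new path which, in this order, tests $n_2=0$, subtracts $\beta$ from $n_1$, passes a vertex $v$, tests $n_1=0$, passes a vertex $v'$, adds $\beta'$ to $n_1$ and tests $n_2=0$. We attach at $v$ a cycle that adds $(-\alpha,1)$ to $(n_1,n_2)$, and at $v'$ a cycle that adds $(\alpha',-1)$.

A walk that enters this subgraph from $s$ with $(\nu,0)$ satisfies $n_1+\alpha n_2=\nu-\beta$ whenever it is at $v$. It can reach $v'$ iff $\nu=\alpha q+\beta$ for some $q$, and then $n_1+\alpha'n_2=\alpha'q$ whenever it is at $v'$. So it can leave at $s$ with $(\nu,0)$, or at $s'$ with $(\alpha'q+\beta',0)$, and in no other way. Walks entering from $s'$ behave symmetrically.

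\smallskip \emph{Step 3.} We now let the walk carry two more integers $u_1,u_2$. They are initially $2$ and always congruent to $2$ modulo $5$. Subdivide each addition edge for $n_c$ by two vertices $w,w'$, numbered in the direction of addition. The three new edges do not change any numbers, and they can only be crossed if $u_c$ divides $2$, $3$ and $2$ respectively. Because of the congruence, this means that $u_c$ equals $2$, $-3$ and $2$ respectively.

At $w$ we allow $(n_c,u_c)$ to be replaced by $(n_c+j,u_c-5j)$ for any $j\in\Z$. At $w'$ we allow any multiple of $5$ to be added to $u_c$. A walk through the three edges then has exactly the effect of the old edge, and a walk that returns to the end where it entered has no effect.

\smallskip \emph{Step 4.} We define the game. For an edge $t$ with the condition that $u_c$ divides $2$ or $3$, let $\kappa_t$ be this number $2$ or $3$. For all other edges and for all vertices $t$ put $\kappa_t=1$. Arrange the gaps in the following consecutive groups:
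\begin{enumerate}
\item The gap $1$, of value $1$.
\item For each vertex or edge $t$, beginning with $t=s_h$, two gaps with sum $\kappa_t$. The register between them is the \emph{switch} of $t$. It is \emph{on} if the left gap is zero and \emph{off} if the right gap is zero.
\item A gap $f$ of value $5$.
\item For $c=1,2$, three gaps with values $5n_c$, $u_c$ and $2-5n_c-u_c$. The two registers between them are called \emph{counter registers}.
\end{enumerate}
The registers at the ends of the groups are called \emph{frame registers}. For a counter register put $o(i)=f$. For the switch of an edge with a condition on $u_c$, let $o(i)$ be the gap of value $u_c$. In all other cases put $o(i)=1$. We introduce locks that allow the following moves:
\begin{enumerate}
\item[(a)] The switch of a vertex may move if the switch of one incident edge is on and all remaining switches are off.
\item[(b)] The switch of an edge may move if the switch of one of its endpoints is on and all remaining switches are off. For a test edge we also require $5n_c=0$.
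\item[(c)] The first (second) counter register for $c$ may move if the switch of a vertex $w$ (a vertex $w'$) belonging to $n_c$ is on and all other switches are off.
\item[(d)] Every register $i\ge4$ may move if $d_2=0$, i.e.\ if the switch of $s_h$ is on.
\end{enumerate}
Let $z^\nu$ be the position with $z_1=0$, $(n_1,n_2)=(\nu,0)$ and $u_1=u_2=2$ in which the switch of $s_0$ is on and all others are off.

Consider a sequence of moves from $z^\nu$, up to the first moment at which the switch of $s_h$ is on. It does not use (d). If a switch is neither on nor off, then no other register can move. After combining consecutive moves we may thus assume that this never happens. By (a) and (b) the set of switches that are on then changes only by steps along the chains
\[\{s\}\leftrightarrow\{s,e\}\leftrightarrow\{e\}\leftrightarrow\{e,s'\}\leftrightarrow\{s'\},\]
where $e$ is an edge from $s$ to $s'$. The switch $i$ of $e$ has to move by $\pm\kappa_e$, which is possible iff $d_{o(i)}$ divides $\kappa_e$. The moves (c) are the operations allowed at $w$ and $w'$. Hence the switch of $s_h$ can be turned on iff the walk can reach $s_h$.

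At $z^\circ$ this switch is on. Conversely, once it is on we have $(z_1,z_2,z_3)=(0,1,1)$, and we reach $z^\circ$ by the following moves of type (d). Move a frame register to make $d_f=1$, and move counter registers to make $u_1=u_2=1$. Then set to $1$ first the other switches, then the counter registers, and finally the frame registers $i\ge 4$. Thus $z^\nu\approx z^\circ$ iff $s_h$ can be reached from $(s_0,\nu)$.
\end{proof}

\section{Generating tuples of small cancellation groups}\label{secsc}

From now on we fix a game. Let $P=\langle m,l\rangle\cong\Z^2$, let $Y$ be a finite set, and put
\[B=P*F(Y),\qquad G_0=B*F(x_1,\ldots,x_k).\]
We write elements of $G_0$ as words $b_0x_{i_1}^{\pm1}b_1\cdots x_{i_s}^{\pm1}b_s$ with \emph{syllables} $b_t\in B$. Such a word is \emph{reduced} if no trivial syllable stands between inverse letters. Its \emph{length} is the number $s$ of $x$-letters. By a \emph{subword} we mean a sequence of consecutive $x$-letters together with the syllables between them.

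For $z\in\Z^k$ put $\bar x_i=x_il^{z_i}$, and let $\T(z)$ be the tuple consisting of $m$, the elements of $Y$ and $\bar x_1,\ldots,\bar x_k$. As $G_0=B*F(\bar x_1,\ldots,\bar x_k)$, it is the basis of a free subgroup $F_z$. Rewriting words in the letters $\bar x_i$ preserves lengths and common subwords. We put
\[m_i=x_imx_i^{-1},\qquad e_a=x_ax_{a+1}^{-1}\quad(1\le a<k),\qquad e_k=x_kl.\]
The link with the game is given by the identities
\begin{equation}\label{eq:twist}
m_i=\bar x_im\bar x_i^{-1},\qquad e_a=\bar x_a\,l^{d_a(z)}\,\bar x_{a+1}^{-1}\quad(1\le a<k).
\end{equation}

\smallskip Suppose that $\theta\in F(m,Y)$ is a reduced word with the following properties. A suitable choice of $Y$ and $\theta$ will be made in Section~\ref{sectop}.
\begin{enumerate}
\item[($\theta$1)] $\theta$ is conjugate to $m^{\pm1}$, and it begins and ends with $m^{\pm1}$.
\item[($\theta$2)] Among the Whitehead edges given by pairs of consecutive letters of $\theta$ there is a path from $m$ to $m^{-1}$ that visits each element of $Y^{\pm1}$ exactly once.
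\end{enumerate}
Consider the following words in the symbols $m_j$ and $e_a$, with one word of the first kind for each lock $\lambda=(i,Z)$:
\begin{equation}\label{eq:patterns}
e_{o(i)}\Big(\prod_{j\ne i}m_jm_j\prod_{a\in Z}e_a\Big)^{100},\quad
e_1\Big(\prod_{j=1}^km_jm_j\Big)^{100},\quad
e_k\Big(\prod_{j=1}^km_jm_j\Big)^{100}.
\end{equation}
Write out the powers, and insert after each symbol a \emph{separator} $y\theta y'$ with $y,y'\in Y$. No letter of $Y$ is to be used more than once as $y$ or $y'$. We denote the resulting words by $R_\lambda$, $R_0$ and $R_*$ respectively.

We need one more word, which depends on a position $z'$. Choose distinct $y,y'\in Y$, read indices modulo $k$, and put
\[E=\Big(\prod_{t=1}^{100k}x_tmx_t^{-1}\,y^{2t}\,x_tl^{z'_t}\,y^{2t+1}\Big)y'.\]
This is a primitive element of $F_{z'}$, as $y'$ occurs only once. Let $\R$ consist of $R_0$ and the $R_\lambda$, let $\R'=\R\cup\{R_*\}$, and let $\R''=\R'\cup\{E\}$. The corresponding quotients of $G_0$ are denoted by $G$, $G'$ and $G''$. We are interested in $G$, the other two groups being auxiliary.

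\smallskip Each relator $R\in\R''$ consists of $100$ \emph{blocks} of equal length and at most two further $x$-letters. A subword of the cyclic word $R$ of length greater than $|R|/4$ therefore contains at least $20$ blocks. The letter $x_i$ occurs in every block of $R$, unless $R=R_\lambda$ for a lock $\lambda$ for $i$, in which case it does not occur in $R$ at all.

A reduced word is \emph{Dehn reduced} for a set of relators if it contains no subword of a cyclic word $R^{\pm1}$ from this set of length greater than $|R|/2$. It is \emph{taut} if it contains none of length greater than $|R|/4$. A cyclically reduced word is \emph{cyclically Dehn reduced} if all its powers are Dehn reduced.

\begin{lem}\label{sc}
The following hold for each of $G$, $G'$, $G''$ and its set of relators.
\begin{enumerate}
\item The group is torsion-free, contains $B$, and is hyperbolic relative to $B$. In particular $B$ is malnormal, every subgroup isomorphic to $\Z^2$ is conjugate into $P$, and every element not conjugate into $B$ lies in a malnormal cyclic subgroup.
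\item If $W$ is Dehn reduced, then every word representing the same element has length at least $|W|/2$. If $W$ is taut, then every such word has length at least $|W|$.
\end{enumerate}
Moreover, the abelianized kernel of $G\to G'$ is a free $\Z G'$-module with basis $R_*$.
\end{lem}

\begin{proof}
Of two consecutive syllables of a relator, at least one has non-trivial image in $F(Y)$. By ($\theta$1) these images are pairwise distinct positive words. Thus a subword of length $3$ determines the relator, the direction and the place at which it occurs. So pieces have length at most $2$, while relators have length at least $400$ and are not proper powers.

Assertion (1) is now standard small cancellation theory over free products, see \cite[Chapter V]{LS}, \cite{BP} and \cite{Os}. The same theory shows that a contractible 2-complex is obtained by dividing the Bass--Serre tree of $G_0$ by the normal closure of the relators and filling in the relator cycles, compare \cite{Ma}. Here the tree has the conjugates of $B$ as vertex stabilizers and one free orbit of edges for each $x_i$.

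For (2), take a reduced diagram bounded by $W$ and a shortest word $W'$ for the same element. Neither side can contain a spur, or the outer arc of a face with at most three inner pieces, in its interior. By \cite[Theorem 9.4]{MW} the diagram is a (possibly degenerate) ladder joining the two endpoints. So each face meets each side in one arc and has at most $4$ further edges. If $W$ is Dehn reduced, a face $R$ has at most $|R|/2$ edges on $W$, hence at least $|R|/2-4\ge|R|/4$ edges on $W'$. If $W$ is taut, a face would have more than $|R|/2$ edges on $W'$, so there are no faces. This proves (2).

Finally let $X$ and $X'$ be the complexes of $G$ and $G'$, and let $L$ be the kernel of $G\to G'$. By (1) it acts freely on $X$. The quotient $X/L$ is $X'$ without the open $R_*$-cells, and these are permuted freely and transitively by $G'$. Hence $H_1(L)=H_1(X/L)=H_2(X',X/L)=\Z G'$.
\end{proof}

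A \emph{probe} at the register $j$ is a word $(x_jmx_j^{-1}bx_j)^{\pm1}$, where $b\in F(m,Y)$ has non-trivial image in $F(Y)$. It is \emph{full} if $b$ is a separator. Its two syllables do not change when it is rewritten in the letter $\bar x_j$. Every block that involves $x_j$ contains a probe at $j$, and this probe is full unless the relator is $E$. For $z\in\Z^k$ let $A_i\le F_z$ be generated by the entries of $\T(z)$ other than $\bar x_i$.

\begin{lem}\label{read}
Let $p\in F_z$ be cyclically reduced.
\begin{enumerate}
\item If the powers of $p$ contain full probes at all $j\ne i$, then $p$ fills $A_i$.
\item Suppose that $p$ lies in a proper free factor of $F_z$, and that a power of $p$ contains more than half of $R^{\pm1}$, where $R\in\R''$. Then either $R=R_\lambda$ for a lock $\lambda$ that is open at $z$, or $R=E$ and $z=z'$.
\end{enumerate}
\end{lem}

\begin{proof}
A full probe at $j$ with separator $y\theta y'$ contributes to the Whitehead graph the path from ($\theta$2), edges from $\bar x_j$ to $m$ and $m^{-1}$, and edges from $\bar x_j^{-1}$ to $y^{-1}$ and $y'$. So one full probe gives a cycle through $m^{\pm1}$ and all of $Y^{\pm1}$, and each full probe at $j$ joins each of $\bar x_j^{\pm1}$ to two distinct vertices of this cycle. This proves (1).

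It also shows that full probes at all registers make the whole graph 2-connected. By Proposition~\ref{whitehead} this excludes $R_0$ and $R_*$ in (2). If $R=R_\lambda$ with $\lambda=(i,Z)$, then a power of $p$ contains $e_a^{\pm1}$ for all $a\in Z$. By \eqref{eq:twist} we get $l^{d_a(z)}\in F(m,Y)$, so $d_a(z)=0$. If $R=E$, then for each $j$ we find in the same way a syllable $l^{z_j'-z_j}y^{2t+1}\in F(m,Y)$, so $z_j=z_j'$.
\end{proof}

\begin{cor}\label{indec}
If $d_1(z)=1$, then $\T(z)$ generates $G$. The group $G$ is freely indecomposable.
\end{cor}

\begin{proof}
By \eqref{eq:twist} we have $e_1^{-1}R_0\in F_z$. So the image of $F_z$ in $G$ contains $e_1$ and hence $l^{d_1(z)}$. This proves the first claim.

Now let all gaps of $z$ have value $1$. Then no lock is open, so by Lemmas~\ref{read} and~\ref{sc} every proper free factor of $F_z$ embeds in $G$. If $G$ were a non-trivial free product, then by Grushko's theorem both factors would be images of proper free factors of $F_z$. Thus $G$ would be free, which is absurd as $P\le G$.
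\end{proof}

The next lemma says that an open lock provides exactly the intended powers of $l$.

\begin{lem}\label{lock}
Suppose that a lock for $i$ is open at $z$. Put $d=d_{o(i)}(z)$, $B_d=\langle m,l^d,Y\rangle$ and $\bar A=\langle A_i,l^d\rangle\le G_0$.
\begin{enumerate}
\item $A_i$ and $\bar A$ have the same image $\Lambda$ in $G$.
\item A reduced word in $\bar A$ that is not Dehn reduced for $\R''$ is equal in $G$ to a shorter word in $\bar A$.
\item $\Lambda\cap B=B_d$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\lambda$ is the open lock, then $e_{o(i)}^{-1}R_\lambda\in A_i$ by \eqref{eq:twist}. So the image of $A_i$ contains $e_{o(i)}$. As $o(i)$ is not adjacent to $i$, it also contains $l^d$. This is (1).

A reduced word in the letters $\bar x_j$ lies in $\bar A$ iff it does not involve $\bar x_i$ and all its syllables lie in $B_d$. Suppose that such a word contains more than half of $R^{\pm1}$. Then $R$ belongs to a lock $(i,Z')$, so $R\in\R$. By \eqref{eq:twist} we have $d_a(z)\in d\Z$ for all $a\in Z'$. Hence all syllables of $R$, written in the $\bar x_j$, lie in $B_d$. Replacing the subword by the rest of the relator gives (2).

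By (2), every element of $\Lambda$ is represented by a Dehn reduced word in $\bar A$. If the element lies in $B$, then this word has length $0$ by Lemma~\ref{sc}. This gives (3).
\end{proof}

The following proposition is the heart of the proof.

\begin{prop}\label{primitive}
Suppose that $z\not\approx z'$. Then every primitive element $p$ of $F_z$ is conjugate in $G$ to a non-trivial word that is cyclically Dehn reduced for $\R''$.
\end{prop}

\begin{proof}
We are free to replace $(z,p)$ by any pair $(\tilde z,\tilde p)$ such that $\tilde z\approx z$ and $\tilde p$ is a primitive element of $F_{\tilde z}$ that is conjugate to $p$ in $G$. So assume that $p$ is cyclically reduced and that $|p|$ is minimal among all such pairs. We may also assume that $p$ is not cyclically Dehn reduced. By Lemma~\ref{read} a power of $p$ then contains more than half of $R_\lambda^{\pm1}$ for an open lock $\lambda=(i,Z)$, and $p$ fills $A:=A_i$. We use the notation of Lemma~\ref{lock} and put $x=\bar x_i$.

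\smallskip Choose $u,v\in A$ and $q$ as in Lemma~\ref{descent}. As $p$ fills $A$ and $q$ does not, $q$ involves $x$. As cyclic words we have
\[q=x^{\varepsilon_1}a_1\cdots x^{\varepsilon_s}a_s,\qquad p=x^{\varepsilon_1}w_1\cdots x^{\varepsilon_s}w_s,\qquad w_t=v_{\varepsilon_t}\,a_t\,v_{-\varepsilon_{t+1}}^{-1},\]
where $a_t\in A$, $\varepsilon_t=\pm1$, $v_1=v$ and $v_{-1}=u^{-1}$. By Lemma~\ref{read} there is a register $j\ne i$ such that no power of $q$ contains a full probe at $j$. Call a reduced word in $A$ \emph{lean} if it contains no full probe at $j$. The $a_t$ are lean, and we observe the following.
\begin{enumerate}
\item[($*$)] Reduced products of at most three lean words, and powers of cyclically reduced lean words, are taut.
\end{enumerate}
Indeed, a word in $A$ that is not taut contains $20$ blocks of the relator of a lock for $i$, and hence $20$ different full probes at $j$. In the words of ($*$) any full probe at $j$ has one of its two syllables at a junction of factors, so there are at most four different ones.

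\smallskip Let $\bar w_t$ be a shortest word in $\bar A$ that equals $w_t$ in $G$, and put
\[\bar p=x^{\varepsilon_1}\bar w_1\cdots x^{\varepsilon_s}\bar w_s.\]
If $\varepsilon_t=-\varepsilon_{t+1}$, then $w_t$ is conjugate to $a_t\neq1$, which is non-trivial in $G$ by ($*$). Hence $\bar p$ is cyclically reduced. The long subword of $R_\lambda^{\pm1}$ does not involve $x$, so it lies in some $w_t$. By Lemma~\ref{lock}(2) all $\bar w_t$ are Dehn reduced and $|\bar p|<|p|$. We claim that $\bar p$ is cyclically Dehn reduced, which will prove the proposition.

\smallskip Suppose that a power of $\bar p$ contains more than half of a relator. This subword does not lie in a single $\bar w_t$. So the relator involves $x_i$, and the subword contains a probe at $i$. The two syllables of this probe are among the $\bar w_t$. Thus there are $t,t'$ such that in $G$
\begin{equation}\label{eq:probe}
va_tv^{-1}=m^{\pm1},\qquad u^{-1}a_{t'}u=b,
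\end{equation}
where $b\in F(m,Y)$ has non-trivial image in $F(Y)$. We use these equations to determine $u$ and $v$.

Write $a_t=c^{-1}ac$ in $A$ without cancellation and with $a$ cyclically reduced. Both $a$ and $c$ are lean. As $a$ is conjugate in $G$ into $B$, its powers have representatives of bounded length. By ($*$) and Lemma~\ref{sc}(2) this forces $a\in F(m,Y)$. The element $\beta=vc^{-1}$ of $\Lambda$ conjugates $a$ to $m^{\pm1}$. As $B$ is malnormal, $\beta\in\Lambda\cap B=B_d$.

Let $\rho\colon B\to F(m,Y)$ be the retraction that kills $l$. Then $\rho(\beta)$ conjugates $a$ to the same element as $\beta$ does. So $\beta\rho(\beta)^{-1}$ centralizes $m$ and lies in $P\cap B_d\cap\ker\rho=\langle l^d\rangle$. We have shown that in $G$
\[v=l^\delta v',\qquad\text{where $\delta\in d\Z$ and $v'=\rho(\beta)c\in A$ is lean.}\]
The same argument applies to the second equation in \eqref{eq:probe}. This time the centralizer of $b$ in $B$ is infinite cyclic, and it meets $\ker\rho$ trivially since $\rho(b)=b$. So $u$ is equal in $G$ to a lean word $u'\in A$.

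\smallskip Let $\tilde z$ arise from $z$ by adding $\delta$ to $z_i$. This is a move. Substituting $u'(xl^\delta)v'$ for $x$ in $q$, we obtain a primitive element $\tilde p$ of $F_{\tilde z}$ that is conjugate to $p$ in $G$. The words between consecutive letters $(xl^\delta)^{\pm1}$ of $\tilde p$ are products of three lean words, so they are taut. In $G$ they agree with the $\bar w_t$ up to multiplication by powers of $l$ on either side. Lemma~\ref{sc}(2) gives $|\tilde p|\le|\bar p|<|p|$ for the cyclic words, which contradicts minimality.
\end{proof}

\section{From the small cancellation group to a knot exterior}\label{sectop}

We first choose $Y$ and $\theta$ so that the relators become disjoint simple closed curves.

\smallskip Take a ball containing trivial arcs $t_0,\ldots,t_k$, parallel to consecutive disjoint arcs of the equator. Attach 1-handles $h_0,\ldots,h_k$, where $h_a$ joins the end of $t_a$ to the beginning of $t_{a+1}$, with indices modulo $k+1$. The arcs and the cores of the handles form a knot $K$. Let $D_a$ be a meridian disk of $h_a$.

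Let $\Delta$ be a disk around the north pole, which serves as the base point. On the boundary surface, outside $\Delta$, choose the obvious disjoint arcs $\mu_a$ and $\epsilon_a$ with endpoints on $\partial\Delta$: the arc $\mu_a$ encircles the first foot of $h_a$, and $\epsilon_a$ runs once over $h_a$. If we denote their classes by $m_a$ and $e_a$, then the complement of $K$ has the fundamental group
\begin{equation}\label{eq:pres}
\langle m_0,\ldots,m_k,e_0,\ldots,e_k\mid e_a^{-1}m_ae_a=m_{a+1}\text{ for all }a\rangle.
\end{equation}
Put $m=m_0$, $l=e_0\cdots e_k$ and $x_i=(e_0\cdots e_{i-1})^{-1}$. This identifies the group with $P*F(x_1,\ldots,x_k)$, consistently with the notation of Section~\ref{secsc}. Here $P$ is the peripheral subgroup of $K$ and $m$ is a meridian.

\begin{lem}\label{curves}
One can attach further 1-handles to $\Delta$, corresponding to a set $Y$ of free generators, and choose $\theta$ satisfying {\rm($\theta$1)} and {\rm($\theta$2)}, such that the resulting handlebody $H$ has the following properties.
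\begin{enumerate}
\item The elements of $\R'\subset G_0=\pi_1(H-K)$ are represented by disjoint simple closed curves on $\partial H$. Each meets $\partial D_a$ once for every occurrence of $e_a$ in its word \eqref{eq:patterns}.
\item Attaching 2-handles to $H$ along the curves of $\R$ yields a handlebody $H'$ of genus at least $2$.
\end{enumerate}
\end{lem}

\begin{proof}
Next to $\mu_0$ draw one more arc $\sigma$ outside $\Delta$, which cuts off an empty disk. For each occurrence of a symbol in \eqref{eq:patterns} take a parallel copy of the corresponding arc $\mu_j$ or $\epsilon_a$, and a parallel copy of $\sigma$. We connect these arcs in the cyclic order prescribed by the words, each symbol being followed by its copy of $\sigma$. For every connection we attach a new 1-handle to $\Delta$, with feet next to the two endpoints concerned, and run over it. This gives disjoint simple closed curves. They represent the words of $\R'$ with each separator $y\theta y'$ replaced by $yy'$, and the copy of $\sigma$ is traversed between $y$ and $y'$. The arcs $\mu_0$ and $\epsilon_0$ have not been used.

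Let $\Sigma$ be the subsurface of the boundary that consists of a smaller disk $\Delta'\subset\Delta$ avoiding all feet, of one band over each new handle alongside the curve, and of one band along $\mu_0$. It is disjoint from the curves, and its fundamental group is $F(m,Y)$. The inner edge of the last band belongs to a component of $\partial\Sigma$ that encircles the foot of $h_0$ and represents $m^{\pm1}$. As long as $\partial\Sigma$ has two other components, we merge them by attaching one more handle with a band over it, enlarging $Y$ accordingly.

In the end there is just one other component. It reads a cyclically reduced word $w=m^{\pm1}w'$ with $1\ne w'\in F(Y)$. The vertices of the Whitehead graph of $\partial\Sigma$ are the ends of the bands, and its edges are the arcs of $\partial\Delta'$ between them. So this graph is a single cycle through all vertices. The component $m^{\pm1}$ accounts for the edge from $m$ to $m^{-1}$, and $w$ accounts for the complementary path.

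Now choose a simple arc $\alpha$ as follows. It starts in the disk cut off by $\sigma$, crosses all copies of $\sigma$, and goes to the neighboring end of the $\mu_0$-band. It then runs once along $\partial\Sigma$, reading $w$, and finally passes through $\Delta'$ to the encircled foot of $h_0$. It meets the curves only in the copies of $\sigma$. Push these along $\alpha$ and across the foot. The curves remain simple and disjoint, and each $yy'$ turns into $y\theta y'$ with
\[\theta=wm^{\pm1}w^{-1}.\]
Clearly ($\theta$1) holds. The subword $w'm^{\pm1}w'^{-1}$ joins the last letter of $w$ to both $m$ and $m^{-1}$. Hence $\theta$ provides all Whitehead edges of the cyclic word $w$, and ($\theta$2) holds. As $\alpha$ misses the disks $D_a$, we have proved (1).

For (2), remove $h_0$ from $H$. On the boundary of the remaining handlebody the pushing is an isotopy. Before this isotopy each curve ran exactly once over a handle that no other curve used. So the 2-handles cancel 1-handles, and we obtain a handlebody. Putting back $h_0$ gives $H'$, whose genus is at least $k+1$.
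\end{proof}

Let $N$ be the exterior of $K$ in $H'$, so that $\pi_1(N)=G$, and put $S=\partial H'$. The curve $R_*$ meets $\partial D_k$ once, and both curves are disjoint from those of $\R$. Let $\gamma\subset S$ be the boundary of a regular neighborhood of $R_*\cup\partial D_k$. It bounds a disk that cuts off a solid torus from $H'$. It represents the element $\gamma=m_kR_*m_k^{-1}R_*^{-1}$ of $G$, which is trivial in $G'$.

\begin{lem}\label{gamma}
No non-trivial power of $\gamma$ is conjugate into $B$, and $\langle\gamma\rangle$ is malnormal in $G$.
\end{lem}

\begin{proof}
Write $R_*=e_kW$, and let $b$ be the first separator of $W$. Then $\gamma$ is conjugate to $mWm_k^{-1}W^{-1}$. This cyclic word is reduced. Every second syllable is either $b^{-1}mb$, or a separator of $R_*$ or its inverse, and none of these occurs in $\R^{\pm1}$. So its powers are taut for $\R$, and the first claim follows from Lemma~\ref{sc}(2).

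By Lemma~\ref{sc}(1) it remains to show that $\gamma$ is not a proper power. As $G'$ is torsion-free, any root of $\gamma$ lies in the kernel of $G\to G'$. In the abelianization $\Z G'$ of this kernel, $\gamma$ represents $m_k-1$, which is not a proper multiple.
\end{proof}

Minsky, Moriah and Schleimer \cite[Theorem 3.1]{MMS} proved that for every $g\ge2$ there are knots in $S^3$ whose exteriors have genus $g$ splittings of arbitrarily large distance in the curve graph. The compression body of such a splitting contains a disk that, after the trivial filling, cuts off a solid torus. Any two such disks in a handlebody are related by a homeomorphism. We can therefore glue a handlebody $V$ to $H'$ so that
\[H'\cup_SV=S^3\]
and $\gamma$ has distance at least $3$ from every curve that bounds an essential disk in $V$.

Let $M_t$ be obtained by gluing $V$ to $N$ after $t$ Dehn twists along $\gamma$. These twists extend over $H'$, so $M_t$ is the exterior of a knot in $S^3$ with meridian $m$. As $V$ is a handlebody, $G\to\pi_1(M_t)$ is onto. Let $S^\circ$ be the complement in $S$ of an open annulus around $\gamma$, and put $M_\infty=N\cup_{S^\circ}V$. This is the exterior of the link $K\cup\gamma$, and the $M_t$ are its Dehn fillings along pairwise distinct slopes on the torus around $\gamma$.

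\begin{lem}\label{link}
The manifold $M_\infty$ is hyperbolic, and $G$ embeds in $\Gamma=\pi_1(M_\infty)$. Elements of $G$ that are conjugate in $\Gamma$ are conjugate in $G$. Every parabolic element of $G$ is conjugate in $G$ into $P$ or into $\langle\gamma\rangle$.
\end{lem}

\begin{proof}
As $N\subset S^3$ and $G$ is freely indecomposable, $N$ is irreducible and $S$ is incompressible in $N$. Every essential annulus in a handlebody is disjoint from an essential disk. The distance condition therefore implies that $S^\circ$ is incompressible in $V$, and that every incompressible annulus in $V$ with boundary in $S^\circ$ is parallel into $S$. By the annulus theorem \cite{JS}, every $\pi_1$-injective singular annulus in $(V,S^\circ)$ is homotopic, as a map of pairs, into $S^\circ$ or into the annulus around $\gamma$.

It follows that $M_\infty$ is irreducible and that $G$ embeds. A free homotopy between essential loops in $N$ can be arranged to meet $V$ in $\pi_1$-injective annuli. These can be replaced by annuli in $S$, which proves the claim on conjugacy.

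Consider a $\pi_1$-injective singular torus that meets $S^\circ$ in as few circles as possible. If it misses $S^\circ$, then it lies in $N$ and is peripheral by Lemma~\ref{sc}(1). Otherwise its annuli in $V$ can be homotoped into the annulus around $\gamma$. By Lemma~\ref{gamma} the same then holds for its annuli in $N$, and again the torus is peripheral. As $\Gamma$ is not virtually abelian, $M_\infty$ is hyperbolic by Thurston's theorem \cite{Th}.

Finally, a loop on the torus around $\gamma$ that is homotopic into $N$ has intersection number zero with each of the two components of $S^\circ$. So it is a power of $\gamma$. The last claim now follows from the claim on conjugacy.
\end{proof}

Any finite set of conjugacy classes of $\Gamma$ stays distinct in all long fillings. We need such a statement for an infinite set, and this is the purpose of the relator $R_*$.

\begin{prop}\label{filling}
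For all sufficiently large $t$ the manifold $M_t$ is hyperbolic and has the following property. Let $W$ and $W'$ be non-trivial words that are cyclically Dehn reduced for $\R'$, with $|W'|>0$. If $W$ and $W'$ are conjugate in $\pi_1(M_t)$, then they are conjugate in $G$.
\end{prop}

\begin{proof}
We first show that the closed geodesics of $M_\infty$ representing such words avoid a fixed neighborhood of the cusp of $\gamma$.

The subgroups $G$ and $B$ of $\Gamma$ are finitely generated and contain $\Z^2$, so they are not virtual fibers. By the tameness and covering theorems \cite{Ag,CG,Ca} they are geometrically finite. Let $C_B\subset C_G\subset\mathbb H^3$ be the convex hulls of their limit sets, and fix $o\in C_B$. Choose a $\Gamma$-invariant family of disjoint horoballs at the cusps. We take them so small that they miss the segments $[o,x_io]$, and that a horoball meets $C_G$ or $C_B$ only if it is centered at a parabolic fixed point of the respective group. Outside the horoballs both groups act cocompactly on their hulls. By Lemmas~\ref{link} and~\ref{gamma} and the malnormality of $B$, the horoballs that meet $C_B$ are $B$-translates of the horoball of $P$. We use the upper half space model, normalized so that the horoball $\mathcal H$ of $\gamma$ consists of the points of height at least $1$.

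\smallskip For $g\in G$ let $\|g\|$ be the least length of a word representing its image in $G'$. This function is subadditive and vanishes on $B$ and on $\langle\gamma\rangle$. There is a constant $c$ such that
\begin{equation}\label{eq:lip}
\|g\|\le c\,(1+d(go,\mathcal H))\qquad\text{for all }g\in G.
\end{equation}
To see this, note that the shortest segment from $go$ to $\mathcal H$ lies in $C_G$. Cut it into its intersections with horoballs and into pieces of length at most $1$. The number of pieces is bounded linearly in its length, and each cutting point is within bounded distance of some $ho$ with $h\in G$. For consecutive points the elements $h^{-1}h'$ lie in finitely many sets of the form $g_1Pg_2$ or $g_1\langle\gamma\rangle g_2$. On these sets $\|\cdot\|$ is bounded, and it is also bounded for the last element $h$. This gives \eqref{eq:lip}.

Let $\xi$ be a point on a segment $[go,gso]$, where $s\in B$ or $s=x_i^{\pm1}$. Then $\xi\notin\mathcal H$. Either $\xi$ is within bounded distance of $gBo$, or it lies in a horoball whose whole boundary is within bounded distance of $gBo$. In both cases $d(gBo,\mathcal H)\le d(\xi,\mathcal H)+\text{const}$. The height of $\xi$ is $e^{-d(\xi,\mathcal H)}$, and $\|\cdot\|$ is constant on $gB$. So by \eqref{eq:lip} this height is at most $c'e^{-\|g\|/c}$ for a constant $c'$. The horizontal Euclidean distance between the endpoints of a geodesic segment is at most twice its maximal height. For $[go,gso]$ it is therefore at most $2c'e^{-\|g\|/c}$.

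\smallskip Now let $W$ be cyclically Dehn reduced for $\R'$ and loxodromic in $\Gamma$, and let $g\in G$. If $|W|=0$, then the axis of $gWg^{-1}$ lies in $gC_B$ and misses $\mathcal H$. Otherwise the bi-infinite word $\cdots WWW\cdots$, read from $go$, defines a piecewise geodesic made of segments as above. It is invariant under $gWg^{-1}$, so it has the same ends as the axis. Let $g_jo$, $j\in\Z$, be its vertices following the successive $x$-letters. By Lemma~\ref{sc}(2) we have $\|g_j^{-1}g_{j'}\|\ge|j-j'|/2$. So for each $r$ at most $4r+1$ indices satisfy $\|g_j\|\le r$. The Euclidean distance between the ends of the axis is thus at most
\[4c'\sum_{r\ge0}(4r+1)e^{-r/c}.\]
This bounds the height of the axis independently of $W$ and $g$. As the axis lies in $C_G$, the only $\Gamma$-translates of $\mathcal H$ that it can meet are $G$-translates. Hence there is a horoball neighborhood $\mathcal U$ of the cusp of $\gamma$ that is disjoint from all these closed geodesics.

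\smallskip For large $t$ the manifold $M_t$ is hyperbolic by the Dehn filling theorem \cite{Th}, and the filling slope has length greater than $2\pi$ on $\partial\mathcal U$. By the Gromov--Thurston $2\pi$-theorem \cite{BH}, the interior of $M_t$ then carries a complete negatively curved metric that agrees with the metric of $M_\infty$ outside $\mathcal U$. Our closed geodesics remain closed geodesics in this metric.

Let $W$ and $W'$ be as in the statement. By Lemma~\ref{sc}, applied to $G'$, neither is conjugate into $\langle\gamma\rangle$, and $W'$ is not conjugate into $P$. So $W'$ is loxodromic by Lemma~\ref{link}. In negative curvature a closed geodesic is the unique shortest loop in its free homotopy class. Thus $W$ is not conjugate into $P$ either, as elements of $P$ are represented by arbitrarily short loops in $M_t$. So $W$ is loxodromic, and its closed geodesic coincides with that of $W'$. Hence $W$ and $W'$ are conjugate in $\Gamma$, and by Lemma~\ref{link} in $G$.
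\end{proof}

\section{Generating tuples of hyperbolic knot groups}

We can now show that every game is realized by Nielsen equivalence in a knot group. This is our main theorem.

\begin{thm}\label{main}
For every game with $k$ registers there exist a hyperbolic knot in $S^3$ with exterior $M$, a meridian-longitude pair $m,l$, and elements $y_1,\ldots,y_r,x_1,\ldots,x_k$ of $\pi_1(M)$, such that the tuples
\[\T(z)=(m,y_1,\ldots,y_r,x_1l^{z_1},\ldots,x_kl^{z_k}),\qquad z\in\Z^k,\]
have the following properties.
\begin{enumerate}
\item If $d_1(z)=1$, then $\T(z)$ generates $\pi_1(M)$.
\item $\T(z^\circ)$ is geometric.
\item $\T(z)\sim\T(z')$ iff $z\approx z'$.
\end{enumerate}
\end{thm}

We first derive the consequences. Apply the theorem to the game of Proposition~\ref{game}, and put $n=1+r+k$ and $\T^\circ=\T(z^\circ)$. The $\T(z^\nu)$ form a computable sequence of generating $n$-tuples, and the set of those $\nu$ with $\T(z^\nu)\sim\T^\circ$ is not recursive. This is Theorem~\ref{thma}. The first of the following corollaries is Theorem~\ref{thmb}.

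\begin{cor}
For this knot it is undecidable whether a generating $n$-tuple is geometric.
\end{cor}

\begin{proof}
Up to isotopy $M$ has only finitely many Heegaard splittings of genus $n$, see \cite[Theorem 1.1]{La}. Fix one representative of each of the finitely many geometric Nielsen classes, one of them being $\T^\circ$. Suppose that we could recognize geometric tuples. A tuple that is not geometric is not equivalent to $\T^\circ$. To a geometric tuple we apply all automorphisms of $F_n$ in turn, using the solution of the word problem, until one of the representatives appears. This would decide equivalence to $\T^\circ$.
\end{proof}

\begin{cor}
The group of this knot has two generating $n$-tuples that are not Nielsen equivalent, although their images in every finite quotient are.
\end{cor}

\begin{proof}
Otherwise we could decide whether $\T(z^\nu)\sim\T^\circ$ by searching simultaneously for an equivalence and for a finite quotient in which there is none.
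\end{proof}

One more lemma is needed for the proof of Theorem~\ref{main}. We keep the notation of Section~\ref{sectop}.

\begin{lem}\label{geometric}
For every $t$ the image of $\T(z^\circ)$ in $\pi_1(M_t)$ is geometric.
\end{lem}

\begin{proof}
Remove $h_1$ from $H$. In the remaining handlebody, what is left of $K$ is a boundary parallel arc, so its exterior $U$ is a handlebody. A presentation of $\pi_1(U)$ arises from \eqref{eq:pres} by adding the generators $Y$ and deleting $e_1$ together with its relation. Thus $m$, $Y$ and the $e_a$ with $a\ne1$ form a basis. Since $e_0^{-1}=x_1$ and $e_ae_{a+1}\cdots e_k=x_al$ for $a\ge2$, the image of this basis is Nielsen equivalent to $\T(z^\circ)$.

The union $\hat V$ of $V$ and the 2-handles of $H'$ is a handlebody with boundary $\partial H$. Enlarge $M_t$ by an outer collar $T^2\times[0,1]$. The complement of $U$ then consists of $\hat V$ and this collar, joined along an annulus whose core on $\partial\hat V$ is $\partial D_1$. The curve $R_0$ bounds a disk in $\hat V$ and meets $\partial D_1$ exactly once. So $\hat V$ is obtained from a thickening of the annulus by attaching 1-handles, and the complement of $U$ is a compression body.
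\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $Y=\{y_1,\ldots,y_r\}$ and $\theta$ as in Lemma~\ref{curves}, and let $M=M_t$ with $t$ as in Proposition~\ref{filling}. The word $E$ plays no role in these choices. We may work with our element $l$, since replacing it by the preferred longitude $lm^j$ does not change the Nielsen class of any $\T(z)$. Assertion (1) follows from Corollary~\ref{indec}, and (2) is Lemma~\ref{geometric}.

\smallskip Suppose that $z'$ arises from $z$ by a move of the register $i$. By Lemma~\ref{lock}(1) the element $l^{d_{o(i)}(z)}$ lies in the subgroup generated by the entries of $\T(z)$ other than $x_il^{z_i}$. Hence $\T(z)\sim\T(z')$. It follows that $z\approx z'$ implies $\T(z)\sim\T(z')$.

\smallskip Conversely, assume that $\T(z)\sim\T(z')$ in $\pi_1(M)$ but $z\not\approx z'$. Form the word $E$ for the position $z'$. As $E$ is primitive in $F_{z'}$, some primitive element $p$ of $F_z$ has the same image in $\pi_1(M)$. By Proposition~\ref{primitive}, $p$ is conjugate in $G$ to a non-trivial word $\bar p$ that is cyclically Dehn reduced for $\R''$. The word $E$ is cyclically Dehn reduced for $\R'$, because pieces have length at most $2$. By Proposition~\ref{filling} the words $\bar p$ and $E$ are conjugate in $G$. Hence $\bar p$ is trivial in $G''$, which contradicts Lemma~\ref{sc}.
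\end{proof}

\end{document}
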